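\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{define}{Definition}[section]
\newtheorem{lemma}[define]{Lemma}
\newtheorem{cor}[define]{Corollary}
\newtheorem{thm}[define]{Theorem}
\newtheorem{prop}[define]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Random Ideals and the Dimension of the\\ Hilbert Scheme of Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimension of the Hilbert scheme of $n$ points in affine $d$-space, over any field, when $n$ is large and $d\ge 20n^{3/4}$, and we identify its unique component of maximum dimension. As a special case, Poonen's lower bound for the dimension of the moduli space of commutative algebras of rank $n$ is exact for all large $n$. The proof shows that a simple generation process produces ideals of colength $n$ over a large finite field almost uniformly.

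We also find the dimension to within a factor $1+o(1)$ whenever $d<n$ and $\log n=o(d)$; such a formula was known for $d\ge n/2$. There is a phase transition at $n\sim(243/32)^{1/3}d^{4/3}$, so the range of the exact formula is best possible apart from the constant $20$.
\end{abstract}

\section{Introduction}

An ideal of $K[x_1,\ldots,x_d]$, where $K$ is a field, has \emph{colength} $n$ if the quotient is a vector space of dimension $n$. These ideals are parametrised by the \emph{Hilbert scheme of points} $\Hilb^n(\A^d)$. The ideals of $n$ distinct points form a family of dimension $nd$, but Iarrobino~\cite{iarrobino} found in 1972 that there are much larger families when $d\ge3$ and $n$ is large. Finding the dimension of $\Hilb^n(\A^d)$, even asymptotically, has been an open problem since then.

Two extremes have been studied. For fixed $d\ge 3$, Brian\c{c}on and Iarrobino~\cite{bi} showed that the dimension has order $n^{2-2/d}$, with upper and lower constants that depend on $d$. When $d\ge n$ the problem is equivalent to finding the dimension of the scheme $\mathfrak B_n$ of commutative unital algebras of rank $n$ with an ordered basis. Poonen~\cite{poonen} proved that
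\[
\dim\mathfrak B_n=\tfrac{2}{27}n^3+O(n^{8/3}),
\]
see also Neretin~\cite{neretin}, and he found the leading term of $\dim\Hilb^n(\A^d)$ for $d\ge n/2$. The method goes back to the enumeration of $p$-groups by Sims~\cite{sims}. In the related problem of counting commutative rings of order $p^n$, Blackburn and McLean~\cite{bm} reduced the error in the exponent to $O(n^{5/2})$. We know of no earlier exact formula for large $n$ and $d\geq 3$, and of no earlier asymptotic formula for $3\le d=o(n)$.

We approach the problem by asking what a uniformly random ideal over a finite field looks like. Our terminology and presentation follow the work of McDiarmid and Yolov~\cite{my} on random perfect graphs. They count \emph{arrangements}, which are graphs with a distinguished central clique. Nearly all the information in an arrangement lies in an unconstrained rectangular array. So they generate a graph by drawing the size of the centre from a concentrated distribution and then filling in the array at random. To control the error, they rebuild each exceptional configuration from a smaller arrangement and some additional data, and show that each exceptional vertex loses more than it gains.

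We describe an analogous process for ideals. No theorem of~\cite{my} is needed. For perfect graphs the necessary structure theorem had been supplied by Pr\"omel and Steger, whereas here we have to prove it. Su and Xia~\cite{sx} and Li and Qiao~\cite{lq} have recently proved that almost all groups of order $p^n$ have Frattini class two. That is the group-theoretic counterpart of our structure theorem in the case $d\ge n$, where the number of generators is unrestricted.

\subsection{Plan of the paper}

In \S~\ref{sec:gen} we define arrangements of ideals and describe the generation process. Theorem~\ref{thm:main} says that its output is very nearly uniform when $d\ge20n^{3/4}$. We also collect our counting tools. The main one, Lemma~\ref{lem:core}, provides every ideal with an approximate centre for which there are few choices.

In \S~\ref{sec:exact} we deduce the exact dimension. Theorem~\ref{thm:exact} states that, for large $n$ and $d\ge20n^{3/4}$,
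\[
\dim\Hilb^n(\A^d)=nd+e\left(\binom{r+1}{2}-e\right)-r(n-1),
\]
where $r=\min\{d,\lfloor 2(n-1)/3\rfloor\}$ and $e=n-1-r$. Corollary~\ref{cor:B} gives the exact value of $\dim\mathfrak B_n$.

In \S~\ref{sec:asymp} we allow far fewer variables. Let $M(k)$ be the largest number of generators needed by an ideal of colength $k$ in $K[[x_1,\ldots,x_d]]$; this is known explicitly. Theorem~\ref{thm:asymp} states that, if $d<n$ and $\log n=o(d)$, then
\[
\dim\Hilb^n(\A^d)=(1+o(1))\max_{1\le k\le n}\,(n-k)M(k).
\]
For example, the dimension is asymptotic to $nd^2/2$ when $d\ll n\ll d^{4/3}$, and to $\frac{2\sqrt{30}}{125}n^{5/2}$ when $d^{4/3}\ll n\le d^2/2$. (We write $a\ll b$ for $a=o(b)$.)

Theorem~\ref{thm:main} is proved in \S~\ref{sec:proofs}, and \S~\ref{sec:concl} lists some questions that remain.

\section{Generating ideals}
\label{sec:gen}

Throughout, $q$ is a prime power with $q>n$. Let $S=\F_q[[x_1,\ldots,x_d]]$, with maximal ideal $\m$. For an ideal $I\subseteq\m$ of finite colength, $\mu(I)=\dim I/\m I$ is the minimum number of generators of $I$. Let $\n$ be the maximal ideal of $A=S/I$. We say that $I$ has \emph{type} $(r,e)$ if $\dim\n/\n^2=r$ and $\dim\n^2=e$, so that its colength is $1+r+e$. We call $I$ \emph{short} if $\m^3\subseteq I$.

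Put $R_r=\binom{r+1}{2}$. For $0\le b\le a$, the number $\gauss ab$ of subspaces of codimension $b$ in $\F_q^a$ is at most $q^{ab}$, and it satisfies
\[
q^{b(a-b)}\le\gauss ab\le4q^{b(a-b)}.
\]

Let us first remove redundant variables. Suppose that $I$ has type $(r,e)$ and colength $n$. The linear forms in $I+\m^2$ form a space $U$ of dimension $d-r$. For each possible $U$, fix a basis $y_1,\ldots,y_r$ of a complement. The map $\F_q[[y_1,\ldots,y_r]]\to A$ is onto, and its kernel $I_0$ lies in the square of the maximal ideal. We recover $I$ from $U$, $I_0$ and the images in $\n^2$ of a basis of $U$. Hence $\mu(I)\le\mu(I_0)+d-r$, and the number of ideals $I$ giving a particular $I_0$ is
\begin{equation}\label{eq:reduce}
\gauss dr q^{(d-r)e}\le 4q^{(d-r)(n-1)}.
\end{equation}
Clearly $I$ is short if and only if $I_0$ is.

\subsection{The process}

An \emph{arrangement} is a pair $(I,J)$ of ideals of finite colength with $\m J\subseteq I\subseteq J\subseteq \m$. We call $J$ its \emph{centre}. Every subspace between $\m J$ and $J$ is an ideal. Thus, if $J$ has colength $k$, then an arrangement with centre $J$ in which $I$ has colength $n$ is given by the kernel of an arbitrary $(n-k)\times\mu(J)$ matrix of rank $n-k$.

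A short ideal $I$ of type $(r,e)$ has the natural centre $J=I+\m^2$. Here $\dim J/\m^2=d-r$ and $\dim\m^2/\m J=R_r$. The number of short ideals of colength $n$ and type $(r,e)$ is
\[
w_r=\gauss dr\, q^{(d-r)e}\gauss{R_r}{e},\qquad e=n-1-r,
\]
which is zero if $e>R_r$.

\begin{define}
The random ideal $Gen(n,d)$ is produced as follows.
\begin{enumerate}
\item Choose $r\in\{1,\ldots,\min(d,n-1)\}$ with probability proportional to $w_r$, and put $e=n-1-r$.
\item Choose uniformly an ideal $J$ of colength $r+1$ with $\m^2\subseteq J\subseteq\m$.
\item Choose uniformly a linear map $J/\m J\to\F_q^e$ whose restriction to $\m^2/\m J$ is onto. Output the preimage in $J$ of its kernel.
\end{enumerate}
\end{define}

Each short ideal of type $(r,e)$ arises from one centre and $|\mathrm{GL}_e(\F_q)|$ maps. So $Gen(n,d)$ is uniform on the short ideals of colength $n$.

To see where the distribution in the first step is concentrated, let
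\[
E_n(r)=e(R_r-e)-r(n-1),\qquad e=n-1-r.
\]
If $e\le R_r$, then $w_r$ lies between $q^{d(n-1)+E_n(r)}$ and $16$ times this number. Direct calculation gives
\[
E_n(r+1)-E_n(r)=1+\tfrac12(r+2)(2n-3r-5).
\]
Therefore, for $n\ge3$, the unique maximum of $E_n$ on $\{1,\ldots,\min(d,n-1)\}$ is at
\[
r_*=r_*(n,d)=\min\{d,\lfloor2(n-1)/3\rfloor\}.
\]
Write $e_*=n-1-r_*$ and $\Delta=d(n-1)+E_n(r_*)$. If $n$ is large and $d\ge20n^{3/4}$, then
\begin{equation}\label{eq:range}
r_*\ge20n^{3/4},\qquad \frac{n-1}3\le e_*\le R_{r_*},\qquad q^{\Delta}\le\sum_r w_r\le16nq^{\Delta}.
\end{equation}

\begin{thm}\label{thm:main}
There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$, $d\ge20n^{3/4}$ and $q>n$. At most $q^{\Delta-r_*^2/200}$ ideals of colength $n$ in $S$ are not short. Consequently, if $I_n$ is uniform on all ideals of colength $n$ in $S$, then the total variation distance satisfies
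\[
d_{TV}(I_n,Gen(n,d))\le q^{-r_*^2/200}.
\]
\end{thm}

The distance here is the proportion of ideals that are not short, so the second assertion follows from the first and~(\ref{eq:range}). We prove the first assertion in \S~\ref{sec:proofs}.

\subsection{Generators and chains}

The width of the array in an arrangement is $\mu(J)$, so we need to know how large this can be. Let
\[
h_j=\binom{d+j-1}{j},\qquad N_j=h_0+\cdots+h_j=\binom{d+j}{j}.
\]
For $j\ge1$, every positive integer $a$ has a unique expansion $a=\sum_{i=b}^j\binom{c_i}{i}$ with $c_j>\cdots>c_b\ge b\ge1$. As usual, put $a^{\langle j\rangle}=\sum_{i=b}^j\binom{c_i+1}{i+1}$ and $0^{\langle j\rangle}=0$. This is a strictly increasing function of $a$.

\begin{thm}[Berman~\cite{berman}; Elias, Robbiano and Valla~\cite{erv}]\label{thm:erv}
Let $k=N_{j-1}+a$, where $j\ge1$ and $0\le a\le h_j$. Over any field, the maximum of $\mu(I)$ among ideals of colength $k$ in a power series ring in $d$ variables is
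\[
M(k)=h_j-a+a^{\langle j\rangle}.
\]
\end{thm}

The maximum is attained by $\m^{j+1}$ together with the lexicographically first $h_j-a$ monomials of degree $j$. The field plays no role, since passing to the associated graded ideal and applying Macaulay's theorem reduces the question to lexicographic monomial ideals. Note that $M$ is non-decreasing.

\begin{cor}\label{cor:mu}
If $I$ has type $(r,e)$, then $\mu(I)\le R_d+e^{3/2}$.
\end{cor}
\begin{proof}
Since $R_r+d-r\le R_d$, we may remove redundant variables and assume that $I\subseteq\m^2$. Adjoin a new variable $y$ and the generators $y^2,yx_1,\ldots,yx_d$. This leaves $e$ unchanged. It raises $\mu$ by $d+1=R_{d+1}-R_d$, because the new generators are independent modulo the cube of the maximal ideal and vanish at $y=0$. Repeating this, we may assume that $e\le R_d$.

Now Theorem~\ref{thm:erv} gives $\mu(I)-R_d\le e^{\langle2\rangle}-e$. If $e=R_s+b$ with $0\le b\le s$, then
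\[
e^{\langle2\rangle}-e=\binom{s+1}{3}+\binom b2\le\frac{es}{2}\le e^{3/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:chain}
Fix an ideal $J$ of finite colength. There are at most $q^{zb}$ ideals $I\subseteq J$ such that $\dim J/I=z$ and $\mu(I')\le b$ for every ideal $I'$ with $I\subseteq I'\subseteq J$.
\end{lemma}
\begin{proof}
A composition series of $J/I$ gives ideals $J=I^{(0)}\supset\cdots\supset I^{(z)}=I$. Each $I^{(i+1)}$ is specified by a hyperplane in $I^{(i)}/\m I^{(i)}$.
\end{proof}

Apply this lemma in $r$ variables, with $J$ the square of the maximal ideal. By Corollary~\ref{cor:mu} and~(\ref{eq:reduce}), the number of ideals in $S$ of colength $n$ and type $(r,e)$ is at most
\begin{equation}\label{eq:crude}
4q^{(d-r)(n-1)+e(R_r+e^{3/2})}.
\end{equation}

\subsection{Approximate centres}

Lemma~\ref{lem:chain} is wasteful if we start from $J=\m$. The next two lemmas find a better starting point. Recall that $J:\m=\{f\in S:\m f\subseteq J\}$.

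\begin{define}
Let $I$ have colength $n$, and let $t$ be a positive integer. A \emph{$t$-centre} of $I$ is an ideal $J=I+T$, where $T$ is generated by at most $t$ linear forms, such that $J:\m$ has colength at most $n/t$.
\end{define}

\begin{lemma}\label{lem:core}
Every ideal $I$ of colength $n$ has a $t$-centre. If it has a $t$-centre of colength $k$, then $\mu(I')\le M(k)+tn$ for every ideal $I'$ with $I\subseteq I'\subseteq\m$.
\end{lemma}
\begin{proof}
Let $A_0=S/I$. For $i=1,\ldots,t$, choose a linear form $\ell_i$ for which multiplication on $A_{i-1}$ has maximum rank, and put $A_i=A_{i-1}/\ell_iA_{i-1}$. These ranks sum to less than $n$. Fix an $i$ for which the rank $\rho$ is at most $n/t$, and write $B=A_{i-1}$ and $\ell=\ell_i$.

We claim that if $b\in B$ and $\ell b=0$, then $xb\in\ell B$ for each linear form $x$. This is an argument of Flanders~\cite{flanders}. Suppose that $xb\notin\ell B$, and let $\ell b_1,\ldots,\ell b_\rho$ be a basis of $\ell B$. The vectors
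\[
(\ell+cx)b_1,\ \ldots,\ (\ell+cx)b_\rho,\ xb
\]
are independent for $c=0$, and hence for all but at most $\rho$ values of $c$. Since $q-1>\rho$, they are independent for some $c\ne0$. But $(\ell+cx)b=cxb$, so $\ell+cx$ has rank greater than $\rho$. This contradiction proves the claim.

Thus the kernel of $\ell$ on $B$, which has codimension $\rho$, maps to a subspace of $A_i$ annihilated by $\m$. So $I+(\ell_1,\ldots,\ell_i)$ is a $t$-centre.

For the second assertion, let $I+T$ be a $t$-centre of colength $k$, and put $J'=I'+T$. Then $J'$ has colength at most $k$, and
\[
\mu(I')\le\dim J'/\m I'=\mu(J')+\dim\m J'/\m I'.
\]
We have $\m J'=\m I'+\m T$, and $\ell I'\subseteq\m I'$ for each of the linear forms $\ell$ generating $T$. So $\m J'/\m I'$ is a quotient of $(\m/I')^t$, and has dimension at most $tn$.
\end{proof}

\begin{lemma}\label{lem:count}
The number of ideals of colength $n$ that have a $t$-centre of colength $k$ is at most
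\[
n\,q^{(n-k)(M(k)+tn)+kM(\lceil n/t\rceil)}.
\]
\end{lemma}
\begin{proof}
Write $M'=M(\lceil n/t\rceil)$. We first count the possible $t$-centres $J$. If $k=1$ then $J=\m$. Otherwise $L=J:\m$ has colength $p$ for some $1\le p\le n/t$, and $(J,L)$ is an arrangement. Given $p$, there are at most $q^{(p-1)M'}$ choices for $L$ by Lemma~\ref{lem:chain}, and then at most $q^{(k-p)M'}$ choices for $J$. So there are at most $nq^{kM'}$ choices for $J$ in all. By Lemmas~\ref{lem:chain} and~\ref{lem:core}, each is a $t$-centre of at most $q^{(n-k)(M(k)+tn)}$ ideals of colength $n$.
\end{proof}

\section{The exact dimension}
\label{sec:exact}

From now on $K$ is an algebraically closed field. Dimension is unchanged by field extension, so our dimension formulas hold over every field. We pass from counting to dimension by the following standard fact.

\begin{lemma}\label{lem:lw}
Let $X$ be a scheme of finite type over $\mathbb Z$ with $|X(\F_q)|=O(q^b)$ as $q\to\infty$ through prime powers. Then $\dim X_K\le b$.
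\end{lemma}
\begin{proof}
An irreducible component of $X_{\overline\F_p}$ of dimension $D$ is defined over some $\F_q$. By the Lang--Weil theorem~\cite{lw} it has $(1+o(1))q^{sD}$ points over $\F_{q^s}$ as $s\to\infty$, so $D\le b$. In characteristic zero, use the fact that $\dim X_{\mathbb Q}=\dim X_{\F_p}$ for all but finitely many $p$.
\end{proof}

The Hilbert scheme is defined over $\mathbb Z$. So are its closed subset of ideals supported at the origin, whose $\F_q$-points are the ideals of colength $n$ in $S$, and the open part of that subset consisting of ideals that are not short.

Let $P(n,d)$ be the dimension over $K$ of the set of ideals of colength $n$ supported at the origin. A finite subscheme of $\A^d$ is a disjoint union of translates of subschemes supported at the origin. Hence the subschemes whose connected components have lengths $n_1,\ldots,n_s$ form a set of dimension at most
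\begin{equation}\label{eq:strata}
\sum_{i=1}^s\big(d+P(n_i,d)\big).
\end{equation}

\begin{thm}\label{thm:exact}
There is an absolute constant $n_0'$ such that, for $n\ge n_0'$ and $d\ge20n^{3/4}$,
\[
\dim\Hilb^n(\A^d)=nd+E_n(r_*).
\]
Exactly one irreducible component has this dimension. It is the closure of the set of translates of short ideals of type $(r_*,e_*)$.
\end{thm}

Families of this kind were studied by Shafarevich~\cite{shaf}, who showed that they give irreducible components for a wide range of types. The point of the theorem is that every other component is smaller.

\begin{proof}
The last two steps of the generation process identify the short ideals of type $(r,e)$ with an open subset of a Grassmann bundle over the Grassmannian of centres $J$. When $e\le R_r$, this set is non-empty and irreducible, of dimension
\[
r(d-r)+e(d-r+R_r-e)=d(n-1)+E_n(r).
\]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:lw}, the ideals at the origin that are not short form a set of dimension less than $\Delta$. Thus $P(n,d)=\Delta$, and only the short ideals of type $(r_*,e_*)$ attain this dimension. Their translates form an irreducible set of dimension $nd+E_n(r_*)$.

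It remains to show that the disconnected subschemes form a set of smaller dimension. Let $\delta(m)=P(m,d)-d(m-1)$, so that~(\ref{eq:strata}) equals $nd+\sum_i\delta(n_i)$. It suffices to prove that
\begin{equation}\label{eq:super}
\delta(m)/m<\delta(n)/n\qquad\text{for }1\le m<n.
\end{equation}
We may suppose that~(\ref{eq:range}) holds from $n_0$ onwards. For $n_0\le m\le n$, the first paragraph shows that $\delta(m)=\max_rE_m(r)$. Suppose that $n_0\le m<n$, and let $r=r_*(m,d)$ and $e=m-1-r$. Then $rR_r>2m^2$ by~(\ref{eq:range}), so
\begin{align*}
\delta(m+1)-\delta(m)&\ge E_{m+1}(r)-E_m(r)=R_r-2e-1-r\\
&\ge R_r-2m>R_r-\frac{rR_r}{m}\ge\frac{eR_r}{m}\ge\frac{\delta(m)}{m}.
\end{align*}
Hence $\delta(m)/m$ is strictly increasing for $n_0\le m\le n$. For $m<n_0$, the estimate~(\ref{eq:crude}) and Lemma~\ref{lem:lw} bound $\delta(m)$ above by an absolute constant. On the other hand $\delta(n)/n\to\infty$ uniformly in $d$, by~(\ref{eq:range}). This proves~(\ref{eq:super}) for large $n$.
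\end{proof}

\begin{cor}\label{cor:B}
For all large $n$, the scheme $\mathfrak B_n$ over $K$ has a unique component of maximum dimension, and
\[
\dim\mathfrak B_n=\frac{2}{27}n^3+\frac19n^2+
\begin{cases}
\frac53n-1&\text{if }n\equiv0\pmod3,\\[2pt]
\frac{14}9n-\frac{20}{27}&\text{if }n\equiv1\pmod3,\\[2pt]
\frac53n-\frac{37}{27}&\text{if }n\equiv2\pmod3.
\end{cases}
\]
\end{cor}
\begin{proof}
As in~\cite{poonen}, consider the quotients of $K[x_1,\ldots,x_n]$ of dimension $n$ equipped with an ordered basis. They form a principal $\mathrm{GL}_n$-bundle over $\Hilb^n(\A^n)$. They also form an open subset of $\mathfrak B_n\times\A^{n^2}$ that meets every fibre over $\mathfrak B_n$. So the components of $\mathfrak B_n$ correspond to those of $\Hilb^n(\A^n)$, with equal dimensions. Now evaluate $n^2+E_n(\lfloor2(n-1)/3\rfloor)$.
\end{proof}

The lower bound in this corollary is due to Poonen~\cite{poonen}.

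\section{The asymptotic dimension}
\label{sec:asymp}

When there are fewer variables, it pays to use a larger centre, since this makes the array wider. Let
\[
D(n,d)=\max_{1\le k\le n}\,(n-k)M(k).
\]

\begin{thm}\label{thm:asymp}
Suppose that $d\to\infty$, $n>d$ and $\log n=o(d)$. Then
\[
\dim\Hilb^n(\A^d)=(1+o(1))D(n,d).
\]
\end{thm}

We keep these assumptions for the whole section. If $N_{j-1}\le n$ then $j=o(d)$, because $N_i\ge2^{\min(i,d)}$. We shall use the identities
\begin{equation}\label{eq:ratios}
h_j=\frac dj\,N_{j-1},\qquad h_{j+1}=\frac{d+j}{j+1}\,h_j .
\end{equation}
First we need two estimates for $M$.

\begin{lemma}\label{lem:M}
Uniformly over $j\ge1$ with $N_{j-1}\le n$, and over integers $a=\theta h_j$ with $0\le\theta\le1$,
\[
M(N_{j-1}+a)=(1+o(1))\big(h_j+h_{j+1}\theta^{1+1/j}\big).
\]
\end{lemma}
\begin{proof}
For $j=1$ the left side is $d+\binom a2$, and the result is clear. Let $j\ge2$ and put $\omega=d/j$, so that $\omega\to\infty$.

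Suppose first that $\theta\ge\omega^{-3/2}$. Choose $s$ with $\binom{s+j-1}{j}\le a<\binom{s+j}{j}$. Then $1\le s\le d$ and $(s/d)^j\le\theta\le((s+j)/d)^j$, so
\[
s\le d\theta^{1/j}\le s+j.
\]
Since $d\theta^{1/j}\ge\omega^{1/4}j$, we have $s/j\to\infty$ and $s\sim d\theta^{1/j}$. By monotonicity,
\[
\frac{as}{j+1}\le\binom{s+j}{j+1}\le a^{\langle j\rangle}\le\binom{s+j+1}{j+1}\le\frac{a(s+j)(s+j+1)}{s(j+1)}.
\]
Hence $a^{\langle j\rangle}-a\sim as/(j+1)\sim h_{j+1}\theta^{1+1/j}$, as required.

For smaller $\theta$, compare $a$ with $\lceil\omega^{-3/2}h_j\rceil$, noting that $h_j\ge\omega^2$. Both $a^{\langle j\rangle}-a$ and $h_{j+1}\theta^{1+1/j}$ are then $O(\omega^{-3/2}h_{j+1})=o(h_j)$.
\end{proof}

\begin{lemma}\label{lem:t}
We have $D(n,d)=\Omega(nM(n))$. Also, there is a positive integer $t=t(n,d)$ with
\[
tn+M(\lceil n/t\rceil)=o(M(n)).
\]
\end{lemma}
\begin{proof}
Write $n=N+a$, where $N=N_{j-1}$ and $0\le a=\theta h_j<h_j$. Since $n>d$, we have $j\ge2$. Put $\omega=d/j$. By~(\ref{eq:ratios}),
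\[
h_j=\omega N,\qquad h_{j+1}=\Theta(\omega h_j),\qquad N_{j-2}=o(h_{j-1}),\qquad N\sim h_{j-1}.
\]

For the first assertion it is enough to show that $M(\lfloor n/2\rfloor)=\Omega(M(n))$. If $a\ge3N$, then $\lfloor n/2\rfloor\ge N+a/4$, and Lemma~\ref{lem:M} gives the result. If $a<3N$, then $M(n)=O(h_j)$. Also $\lfloor N/2\rfloor=N_{j-2}+(\frac12+o(1))h_{j-1}$, so $M(\lfloor n/2\rfloor)\ge(\frac14+o(1))h_j$.

For the second assertion, take $t=\lceil\omega^{1/2}\rceil$. Suppose first that $n\le\omega^{2/5}N$. Then $tn=o(h_j)$ and $\lceil n/t\rceil=o(h_{j-1})$, so
\[
M(\lceil n/t\rceil)\le M(N_{j-2}+\lceil n/t\rceil)=O(h_{j-1})+o(h_j)=o(h_j).
\]
This suffices, since $M(n)\ge h_j$.

Now suppose that $n>\omega^{2/5}N$. Then $a\sim n$ and $\theta=\Omega(\omega^{-3/5})$, so
\[
M(n)=\Omega(h_{j+1}\theta^{3/2})=\Omega(\omega a\theta^{1/2})=\Omega(\omega^{7/10}n).
\]
Thus $tn$ and $h_j\le\omega^{3/5}n$ are both $o(M(n))$. Finally $\lceil n/t\rceil=o(a)$, and so
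\[
M(\lceil n/t\rceil)\le M(N+\lceil n/t\rceil)=O(h_j)+o(M(n))=o(M(n)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
Write $D=D(n,d)$. Lemma~\ref{lem:t} implies that $nd\le n^2=o(D)$.

For the lower bound, choose $k$ with $(n-k)M(k)=D$, and a monomial ideal $J$ of colength $k$ with $\mu(J)=M(k)$. Note that $M(k)\ge D/n>n$. The arrangements with centre $J$ give a Grassmannian of ideals of colength $n$. (This is the construction of~\cite{iarrobino}, with $J$ in place of a power of $\m$.) Its dimension is
\[
(n-k)\big(M(k)-(n-k)\big)\ge D-n^2.
\]

For the upper bound, take $t$ from Lemma~\ref{lem:t}. Lemmas~\ref{lem:core}, \ref{lem:count} and~\ref{lem:lw} show that, for every $m\le n$,
\[
\frac{P(m,d)}{m}\le\max_{1\le k\le m}\Big(1-\frac km\Big)M(k)+tm+M(\lceil m/t\rceil)
\le\frac Dn+tn+M(\lceil n/t\rceil).
\]
By~(\ref{eq:strata}), the dimension is at most $nd+D+o(nM(n))=(1+o(1))D$.
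\end{proof}

When $n$ is polynomial in $d$, the answer takes a simple form.

\begin{cor}\label{cor:poly}
Fix $j\ge2$ and let $c_j=(j!)^{1/j}/(j+1)$. If $d^{j-1}\ll n\le d^j/j!$, then
\[
\dim\Hilb^n(\A^d)\sim\max_{0\le a\le n}\,(n-a)\Big(\frac{d^j}{j!}+c_ja^{1+1/j}\Big).
\]
In particular, within this range,
\[
\dim\Hilb^n(\A^d)\sim
\begin{cases}
nd^j/j!&\text{if }n\ll d^{j^2/(j+1)},\\[4pt]
\dfrac{jc_j}{2j+1}\Big(\dfrac{j+1}{2j+1}\Big)^{1+1/j}n^{2+1/j}&\text{if }n\gg d^{j^2/(j+1)}.
\end{cases}
\]
\end{cor}
\begin{proof}
Substitute Lemma~\ref{lem:M} into Theorem~\ref{thm:asymp}, using $N_{j-1}=o(n)$. The values $k\le N_{j-1}$ give at most $nh_j$, which matches the term $a=0$. For the last formula, note that $(n-a)a^{1+1/j}$ is largest at $a=\frac{j+1}{2j+1}n$.
\end{proof}

\begin{cor}\label{cor:transition}
Let $n\sim\lambda d^{4/3}$, where $\lambda>0$ is fixed. Then the ratio of $\dim\Hilb^n(\A^d)$ to $nd^2/2$ has a limit. The limit is $1$ if $\lambda^3\le243/32$, and is greater than $1$ otherwise.
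\end{cor}
\begin{proof}
By Corollary~\ref{cor:poly} with $j=2$, the limit is
\[
\frac2\lambda\,\max_{0\le x\le\lambda}\,(\lambda-x)\Big(\frac12+\frac{\sqrt2}{3}x^{3/2}\Big).
\]
Taking $x=0$ gives $1$. The limit exceeds $1$ exactly when $\frac{\sqrt2}{3}(\lambda-x)x^{1/2}>\frac12$ for some $x$. The left side is largest at $x=\lambda/3$, where it equals $\frac{2\sqrt2}{9\sqrt3}\lambda^{3/2}$.
\end{proof}

In this range the expression in Theorem~\ref{thm:exact} is asymptotic to $nd^2/2$. So that theorem becomes false if $20$ is replaced by any constant less than $(32/243)^{1/4}\approx0.602$.

\section{Proofs for the generation process}
\label{sec:proofs}

We now prove Theorem~\ref{thm:main}. Nothing from \S~\ref{sec:exact} or \S~\ref{sec:asymp} is used. Most of the work concerns ideals with no redundant variables.

\begin{prop}\label{prop:key}
Let $r$ be sufficiently large, and let $n=1+r+e$ satisfy $n^{3/2}\le r^2/100$. For $q>n$, the number of ideals of type $(r,e)$ in $\F_q[[x_1,\ldots,x_r]]$ that are not short is at most
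\[
q^{e(R_r-e)-r^2/40}.
\]
\end{prop}

Until the proposition is proved we take $d=r$ and write $R=R_r$. We consider only ideals $I$ of type $(r,e)$, so $I\subseteq\m^2$. Let $u=\lfloor r/2\rfloor$. Call $I$ \emph{narrow} if there are $u$ variables whose monomials of degree two span $\n^2/\n^3$, and \emph{wide} otherwise.

This division is taken from Sims~\cite{sims}; see~\cite{poonen,bm} for its use with rings. He exploited the facts that a small spanning set of generators determines much of the multiplication, and that it is rare for no such set to exist. We need sharper forms of both estimates, because the margin in the proposition is only of order $r^2$, while $e$ may be much larger than $r$.

\subsection{Narrow ideals}

\begin{lemma}\label{lem:narrow}
At most $q^{e(R-e)-r^2/35}$ narrow ideals are not short.
\end{lemma}
\begin{proof}
Let $I$ be such an ideal. In $A=S/I$ put
\[
W=\n^2,\qquad Z=\{w\in W:\n w=0\},\qquad z=\dim Z,\qquad\kappa=e-z.
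\]
Since $I$ is not short, $\kappa\ge1$. We regard $W/Z$ as the exceptional part of $A$, and show that each of its dimensions costs $\Omega(r^2)$ in the exponent.

Order the variables so that the first $u$ show that $I$ is narrow. In the associated graded algebra of $A$, let $V$ be the span of all the variables and $X$ the span of the first $u$. Then $V^2=X^2$. If $V^i=X^i$ with $i\ge2$, then $V^{i+1}=(VX)X^{i-1}=X^{i+1}$. It follows that the subalgebra $B$ of $A$ generated by $x_1,\ldots,x_u$ contains $W$, and
\begin{equation}\label{eq:split}
A=B\oplus\F_qx_{u+1}\oplus\cdots\oplus\F_qx_r .
\end{equation}

Let $Y_a=\{w\in W:x_1w=\cdots=x_aw=0\}$, so that $Y_r=Z$. We order the remaining $v=r-u$ variables greedily. Once $i$ of them have been placed, the kernels on $Y_{u+i}$ of the other $v-i$ intersect in $Z$. So one of these kernels has codimension at least $\dim(Y_{u+i}/Z)/(v-i)$ in $Y_{u+i}$, and we place that variable next. By induction $\dim(Y_{u+i}/Z)\le\kappa(v-i)/v$, that is,
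\begin{equation}\label{eq:Y}
\dim Y_{u+i}\le e-\frac{i\kappa}{v}\qquad(0\le i\le v).
\end{equation}

There are at most $n\cdot r!$ choices for $\kappa$ and the ordering. Fix them. We rebuild $I$ in three steps.

\medskip\noindent\emph{Step 1: an arrangement in $u$ variables.}
Let $I_0$ and $J_0$ be the kernels of the maps from $\F_q[[x_1,\ldots,x_u]]$ onto $B$ and $B/Z$. Then $(I_0,J_0)$ is an arrangement with $\dim J_0/I_0=z$, and $J_0$ has codimension $\kappa$ in the square of the maximal ideal. By Corollary~\ref{cor:mu} and Lemma~\ref{lem:chain}, there are at most $q^{\kappa(R_u+\kappa^{3/2})}$ choices for $J_0$, and $\mu(J_0)\le R_u+\kappa^{3/2}$. There are then at most $4q^{z(R_u+\kappa^{3/2}-z)}$ choices for $I_0$. So this step allows at most
\[
4q^{e(R_u+\kappa^{3/2})-z^2}
\]
choices, and it determines $B$, $W$ and $Z$.

\medskip\noindent\emph{Step 2: the products $x_ax_b$ with $a\le u<b$.}
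These lie in $W$, so there are at most $q^{euv}$ choices. They determine the action of every variable on $W$. Indeed, $W$ is spanned by elements $x_af$ with $a\le u$ and $f\in B$, and $x_b(x_af)=(x_ax_b)f$ can be calculated in $B$. In particular the spaces $Y_a$ are now known, and we discard the choices that violate~(\ref{eq:Y}).

\medskip\noindent\emph{Step 3: the products $x_ax_b$ with $u<a\le b$.}
Choose these in order of increasing $a$. For each $c<a$ we have
\[
x_c(x_ax_b)=x_a(x_cx_b),
\]
and the right side is already known. So $x_ax_b$ is confined to a coset of $Y_{a-1}$. When $a=u+i+1$ there are $v-i$ values of $b$. By~(\ref{eq:Y}), the number of choices in this step is at most $q$ to the power
\[
\sum_{i=0}^{v-1}(v-i)\Big(e-\frac{i\kappa}{v}\Big)=eR_v-\frac{\kappa(v^2-1)}{6}\le eR_v-\frac{\kappa r^2}{25}.
\]

\medskip
By~(\ref{eq:split}), these data determine the multiplication in $A$ and the images of the variables, and so they determine $I$. Now $R_u+uv+R_v=R$, $z^2\ge e^2-2e\kappa$ and $e\kappa^{1/2}\le n^{3/2}\le r^2/100$. Hence the exponents from the three steps sum to at most
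\[
e(R-e)+\kappa\Big(\frac{r^2}{100}+2e-\frac{r^2}{25}\Big)\le e(R-e)-(0.03-o(1))r^2 .
\]
The remaining factor is $4n\cdot r!\le q^{r+2}$, and the lemma follows.
\end{proof}

\subsection{Wide ideals}

\begin{lemma}\label{lem:wide}
There are at most $q^{eR-r^3/500}$ wide ideals.
\end{lemma}
\begin{proof}
Let $t=\lceil2n/r\rceil\le3n/r$. Since $n^3\le r^4/10^4$ and $\lceil n/t\rceil\le\lceil r/2\rceil$, we have
\begin{equation}\label{eq:terrors}
tn^2\le\frac{3r^3}{10^4},\qquad M(\lceil n/t\rceil)\le r+\frac{r^2}{8}.
\end{equation}
Every ideal has a $t$-centre by Lemma~\ref{lem:core}. We count the wide ideals with a $t$-centre of a given colength $k$. Corollary~\ref{cor:mu} shows that $M(k)\le R+k^{3/2}$.

Suppose first that $k>3r$. Then $n-k=e-(k-r-1)\le e-0.6k$, and $nk^{3/2}\le kn^{3/2}\le kr^2/100$. So the exponent in Lemma~\ref{lem:count} is at most
\[
eR-0.3kr^2+\frac{kr^2}{100}+\frac{kr^2}{10^4}+k\Big(r+\frac{r^2}{8}\Big)\le eR-\frac{kr^2}{10}.
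\]

Now suppose that $k\le3r$. Let $g=\lfloor r/4\rfloor$ and $p=\lfloor r/8\rfloor$, so that $g+2p\le u$. The monomials of degree two in $x_1,\ldots,x_g$ span a subspace of codimension at least $p$ in $\n^2/\n^3$. Otherwise we could complete them to a spanning set using at most $2p$ further variables, and $I$ would be narrow.

Put $e_2=\dim\n^2/\n^3$. The ideal $I+\m^3$ is therefore cut out by $e_2$ linear functionals on $\m^2/\m^3$, of which $p$ may be taken to vanish on $R_g$ specified monomials. Given $e_2$, this leaves at most $q^{e_2R-pR_g}$ choices for $I+\m^3$, and $pR_g\ge r^3/300$ for large $r$. By Lemmas~\ref{lem:chain} and~\ref{lem:core}, there are then at most $q^{(e-e_2)(M(k)+tn)}$ choices for $I$. Using~(\ref{eq:terrors}) and $n\le r^{4/3}$, the total exponent is at most
\[
eR+n(3r)^{3/2}+tn^2-\frac{r^3}{300}\le eR-\frac{r^3}{400}.
\]

Summing over $k$ and $e_2$, and including the factor $n$ in Lemma~\ref{lem:count}, costs a factor at most $2n^2\le q^3$.
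\end{proof}

Since $e^2\le r^{8/3}=o(r^3)$, Proposition~\ref{prop:key} follows from Lemmas~\ref{lem:narrow} and~\ref{lem:wide}.

\subsection{Proof of Theorem~\ref{thm:main}}

We return to $d$ variables, with $n$ large and $d\ge20n^{3/4}$. We count the ideals of each type $(r,e)$ that are not short.

Suppose first that $r\ge r_*/2$. Then $r\ge10n^{3/4}$ by~(\ref{eq:range}), so Proposition~\ref{prop:key} applies. By~(\ref{eq:reduce}), the number of these ideals is at most
\[
4q^{d(n-1)+E_n(r)-r^2/40}\le4q^{\Delta-r_*^2/160}.
\]

Now suppose that $r<r_*/2$. The function $x^2(n-1-x)$ increases on $[0,2(n-1)/3]$, and $n-1-r_*/2\le2e_*$. Hence $er^2\le e_*r_*^2/2$. The exponent in~(\ref{eq:crude}) is therefore at most
\[
d(n-1)+\tfrac14e_*r_*^2+n^{5/2}+O(n^2),
\]
whereas $\Delta=d(n-1)+\frac12e_*r_*^2+O(n^2)$. By~(\ref{eq:range}), the difference between the two is at least
\[
\frac{(n-1)r_*^2}{12}-\frac{nr_*^2}{400}-O(n^2)\ge r_*^2 .
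\]

There are fewer than $n$ types. So at most $4nq^{\Delta-r_*^2/160}\le q^{\Delta-r_*^2/200}$ ideals of colength $n$ are not short. This completes the proof of Theorem~\ref{thm:main}, and with it the proofs of Theorem~\ref{thm:exact} and Corollary~\ref{cor:B}. \qed

\section{Concluding remarks}
\label{sec:concl}

We have found the dimension of $\Hilb^n(\A^d)$ exactly for large $n$ and $d\ge20n^{3/4}$, and asymptotically as long as $d$ grows faster than $\log n$. In both cases, arrangements with a suitably chosen centre attain the answer.

We did not try to optimise the constant $20$ or to estimate $n_0'$. Corollary~\ref{cor:transition} shows that short ideals give the correct leading term down to $d\sim(32/243)^{1/4}n^{3/4}$. Does Theorem~\ref{thm:exact} hold with any constant greater than $(32/243)^{1/4}$ in place of $20$? Beyond the transition we know the dimension only asymptotically, and we have not identified the largest component.

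The proof of Theorem~\ref{thm:asymp} needs $M(n)/n\to\infty$, so it gives no asymptotic formula when $n$ is exponential in $d$. In particular it does not settle the case of fixed $d\ge3$.

Finally, the hypothesis $q>n$ costs nothing in the study of dimension, but our proof of Lemma~\ref{lem:core} uses it. It would be interesting to know whether the generation process is almost uniform over a fixed finite field whenever $d$ is at least a large constant times $n^{3/4}$.

\end{document}
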